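\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\dot H^{s_c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\dR}{\frac{dR}{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Fourth-order Schr\"odinger equation in all dimensions]{Scattering for the defocusing fourth-order Schr\"odinger equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
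We study the equation $iu_t+\Delta^2u+|u|^pu=0$ on $\R^d$ for $d\ge1$ and $s_c=\frac d2-\frac4p\ge0$. We prove that a solution which stays bounded in $\dot H^{s_c}$ is global and scatters. The only further hypothesis is a smoothness condition on the nonlinearity, which is void for $d\le12$. Miao and Zheng treated $s_c\ge1$ in high dimensions. In particular, we obtain global well-posedness and scattering for arbitrary data in the energy-critical problem for $d=5,6,7$ and in the mass-critical problem for $d\le4$. The main tool is a virial identity whose vector field depends nonlinearly on the mass density and is adapted to the time average of the stress tensor. It excludes minimal blow-up solutions of infinite mass.
\end{abstract}

\section{Introduction}
We consider the Cauchy problem for the defocusing fourth-order Schr\"odinger equation (FNLS)
\begin{equation}\label{eq}
iu_t+\Delta^2u+f(u)=0,\qquad u(0)=u_0\in\Hc(\R^d),
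\end{equation}
where $f(u)=|u|^pu$ and $s_c=\frac d2-\frac4p\ge0$. The mass and the energy
\[
M(u)=\int|u|^2dx,\qquad E(u)=\int\Big(\frac12|\Delta u|^2+\frac{|u|^{p+2}}{p+2}\Big)dx
\]
are conserved when they are finite. The scaling $u\mapsto\la^{4/p}u(\la^4t,\la x)$ preserves both the equation and the $\Hc$ norm. The problem is called mass-critical if $s_c=0$ and energy-critical if $s_c=2$.

The model goes back to Karpman and Shagalov \cite{KS}, and the dispersive estimates are due to Ben-Artzi, Koch and Saut \cite{BKS}. In the energy-critical case, scattering was proved by Pausader for radial data when $d\ge5$ \cite{P1} and for all data when $d=8$ \cite{P2}, and by Miao, Xu and Zhao \cite{MXZ} when $d\ge9$. The mass-critical case was settled for $d\ge5$ by Pausader and Shao \cite{PS}. For $H^2$ data with $0<s_c<2$ we refer to \cite{P1,PX}, and for the focusing equation to the recent work of Inui, Komada and Nishimura \cite{IKN}.

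When $s_c\notin\{0,2\}$ no conservation law controls the critical norm, and one assumes that it stays bounded. For the second-order equation (NLS), scattering under this assumption was studied by Kenig and Merle \cite{KM2}, Killip and Visan \cite{KV} and Murphy \cite{Mu}, building on \cite{Bo,CKSTT,KM}. For FNLS, Miao and Zheng \cite{MZ} proved it for $d\ge9$ and $s_c\ge1$; the journal version of their paper also includes $d=8$. In this paper we remove the restriction on the dimension and lower the regularity to $s_c\ge0$.

\begin{definition}
A solution on an interval $I$ is a function $u\in C(I;\Hc)$ which satisfies the Duhamel formula and lies, on compact subintervals, in the Strichartz space of the local theory (see Section 2). It scatters if $I=\R$ and $e^{-it\Delta^2}u(t)$ converges in $\Hc$ as $t\to\pm\infty$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
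Let $d\ge1$ and $s_c\ge0$. If $p$ is not an even integer, assume $s_c<2+p$. Let $u:I\times\R^d\to\mathbb C$ be a maximal-lifespan solution to \eqref{eq} with $\|u\|_{L^\infty_t(I;\Hc)}<\infty$. Then $I=\R$, $u\in L^{(d+4)p/4}_{t,x}(\R\times\R^d)$, and $u$ scatters.
\end{theorem}

\begin{corollary}
Let $d\ge1$, $p=\frac8d$ and $u_0\in L^2$, or let $d\ge5$, $p=\frac8{d-4}$ and $u_0\in\dot H^2$. Then the solution to \eqref{eq} is global and scatters.
\end{corollary}

\begin{remark}
(i) To our knowledge, the corollary is new for $d\le4$ in the mass-critical case and for $d=5,6,7$ in the energy-critical case.

(ii) The smoothness condition is that of \cite{MZ}. It reads $2p^2-(d-4)p+8>0$, so it excludes nothing when $d\le12$. We do not remove it for $d\ge13$.

(iii) For $d\ge9$ and $s_c\ge1$, Theorem \ref{main} is \cite[Theorem 1.1]{MZ}, which we quote. We prove all the other cases, and so we assume from now on that
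\begin{equation}\label{range}
d\le8\qquad\text{or}\qquad0\le s_c<1.
\end{equation}
\end{remark}

\subsection{Outline of the proof of Theorem \ref{main}}
Let $Z$ be the Strichartz norm defined in \eqref{ZY} below. Let $\mathcal Z(E)$ be the supremum of $\|u\|_{Z(I)}$ over all solutions on compact intervals $I$ with $\|u\|_{L^\infty_t\Hc}\le E$. Put $E_c=\sup\{E:\mathcal Z(E)<\infty\}$, which is positive by the small data theory. It suffices to prove $E_c=\infty$, and we suppose the contrary.

Let $\cA$ be the set of maximal-lifespan solutions with $\|u\|_{L_t^\infty\Hc}\le E_c$ whose $Z$ norm is infinite in both time directions.

\begin{theorem}[Compactness]\label{compact}
The set $\cA$ is nonempty and is closed under convergence of the data in $\Hc$. The set of all $u(t)$ with $u\in\cA$ is compact in $\Hc\setminus\{0\}$ modulo scaling and translation.
\end{theorem}

For $u\in\cA$ define the length scale $\la(t)$ by $\|e^{\la(t)^2\Delta}u(t)\|_{\Hc}=\frac12\|u(t)\|_{\Hc}$. It depends continuously on $u(t)$. By Theorem \ref{compact} there are centers $x(t)$ such that the normalized profiles
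\[
\la(t)^{4/p}\,u\big(t,x(t)+\la(t)\,\cdot\,\big)
\]
lie in a fixed compact set $\mathcal K\subset\Hc\setminus\{0\}$. Thus every member of $\cA$ is almost periodic modulo symmetries.

\begin{theorem}[The enemies]\label{enemies}
If $s_c<2$, then $\cA$ contains either a global solution with $\la\ge1$, or a self-similar solution, meaning one with $I=(0,\infty)$ and $\la(t)^4\sim t$. If $s_c\ge2$, then every member of $\cA$ is global, and one of them has $\la\le1$.
\end{theorem}

\begin{theorem}[Additional regularity and decay]\label{regular}
Let $u$ be one of the solutions singled out in Theorem \ref{enemies}. If $s_c<2$, then $u\in L^\infty_t\dot H^s$ for some $s>2$ (on $t\ge1$ in the self-similar case). If $s_c>2$, then $u\in L^\infty_t\dot H^s$ for some $s<2$.
\end{theorem}

After this, only solutions that are compact in the energy space remain. The argument of \cite{MZ} proves that the mass is finite and applies an interaction Morawetz estimate. In low dimensions, arguments insensitive to the sign of $f$ cannot give finite mass, since the focusing ground state decays only like $|x|^{4-d}$. We therefore allow infinite mass, and use the following observation.

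A large amount of mass can only move slowly, so its smoothed density is almost static while the core of the solution moves by its own size. The mass in a ball of radius $R$ is $O(R^{2s_c})$ with $2s_c<d$. Hence the smoothed density is superharmonic near the core at suitable scales, and its negative gradient is an expanding vector field there. The stress tensor of the solution is not isotropic, but on suitable time intervals its local averages are close to one matrix $\Sigma$. We smooth with Gaussians of covariance $R^2\Sigma$ and obtain a monotone quantity.

Several ingredients come from earlier work. The reduction follows Bourgain \cite{Bo} and Kenig and Merle \cite{KM}. The no-waste and double Duhamel formulas are used as in \cite{CKSTT,KTV,KV,MZ,PS}. Averaging an interaction weight over scales is an idea of Dodson \cite{Do}. Su and Zhao \cite{SZ} recently chose the radius of a Morawetz weight from the mass density, in their work on the focusing energy-critical NLS; our functional is different. In Theorem \ref{regular} we trade time regularity for space regularity as in Kato \cite{Ka}. For $d\le4$, where the double Duhamel integral diverges, we combine a decomposition in the spirit of Enss \cite{En} with a De Giorgi iteration.

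Section 2 contains the local theory and the proof of Theorem \ref{enemies}. In Section 3 we exclude all the scenarios, assuming Theorem \ref{regular}, which is proved in Section 4. Theorem \ref{compact} is proved in the Appendix.

\subsection{Notations}
Implicit constants may depend on $d$, $p$ and $\cA$, and on the solution given by Theorem \ref{enemies}. We fix a smooth radial $\varphi$ with $0\le\varphi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. The multiplier $P_{\le N}$ has symbol $\varphi(\xi/N)$, and $P_{>N}=1-P_{\le N}$, $P_N=P_{\le N}-P_{\le N/2}$. Sums over frequencies are dyadic. For matrices, $A:B=\sum A_{jk}B_{jk}$ and $|A|^2=A:A$. Throughout,
\[
r=p+2,\qquad\theta=\frac d4\Big(1-\frac2r\Big).
\]
Thus $\dot H^{2\theta}\subset L^r$, and $2\theta$ lies strictly between $s_c$ and $2$ unless $s_c=2$.

\section{Preliminaries}
\subsection{Strichartz estimates and nonlinear estimates}
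For $2\le b\le\infty$ and $\beta=d(\frac12-\frac1b)$, the dispersive estimates of \cite{BKS} give
\begin{equation}\label{disp}
\|e^{it\Delta^2}\|_{L^{b'}\to L^b}\lesssim|t|^{-\beta/2},\qquad
\|P_Ne^{it\Delta^2}\|_{L^{b'}\to L^b}\lesssim N^{2\beta}(1+N^4|t|)^{-\beta}.
\end{equation}
Call $(a,b)$ admissible if $2\le a\le\infty$, $2\le b<\infty$ and $\frac2a+\frac db\le\frac d2$. Put $\gamma(a,b)=\frac d2-\frac db-\frac4a$. If $z_t=i(\Delta^2z+H)$, then for admissible pairs
\begin{equation}\label{str}
\big\||\nabla|^{s-\gamma(a,b)}z\big\|_{L^a_tL^b_x}\lesssim\|z(t_0)\|_{\dot H^s}+\big\||\nabla|^{s+\gamma(\tilde a,\tilde b)}H\big\|_{L^{\tilde a'}_tL^{\tilde b'}_x}.
\end{equation}
This follows from \eqref{disp}, \cite{KT} and Bernstein's inequality; see \cite{P1}.

Let $\gamma_0=\min(s_c,1)$ and $\sigma=s_c-\gamma_0$. Fix $a_2\in[2,\infty)$ with $\frac{\gamma_0}2\le\frac1{a_2}<\frac{d+2\gamma_0}8$, taking $a_2=2$ if $d\ge5$. Put $a_1=(p+1)a_2'$, and define $b_0,b_1,b_2$ by
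\[
\gamma(a_1,b_0)=s_c,\qquad\gamma(a_1,b_1)=\gamma_0,\qquad\gamma(a_2,b_2)=-\gamma_0.
\]
These pairs are admissible. Moreover $a_1>2$, $\frac2{a_1}+\frac d{b_1}<\frac d2$ and $\frac1{b_2'}=\frac1{b_1}+\frac p{b_0}$. We set
\begin{equation}\label{ZY}
Z=L^{a_1}_t\dot W^{\sigma,b_1}_x\subset L_t^{a_1}L_x^{b_0},\qquad Y=L^{a_2'}_t\dot W^{\sigma,b_2'}_x.
\end{equation}
If $\sigma>0$, then $\sigma\le3-\frac4p$ by \eqref{range}, and so $\lceil\sigma\rceil<p$. The fractional product and chain rules \cite{CW} therefore apply to $f$ and its first derivatives. They give (by H\"older's inequality alone if $\sigma=0$)
\begin{equation}\label{lip}
\|f(u)-f(v)\|_Y\lesssim(\|u\|_Z+\|v\|_Z)^p\,\|u-v\|_Z.
\end{equation}

\subsection{Local well-posedness and stability}
The contraction principle and subdivision of the time interval yield the following standard consequences of \eqref{str} and \eqref{lip}.

\begin{proposition}\label{lwp}
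(i) Each $u_0\in\Hc$ has a unique maximal-lifespan solution. If its $Z$ norm is finite in one time direction, then in that direction it is global, it scatters, and the left side of \eqref{str} with $s=s_c$ is finite for all admissible pairs. For small data, $\|u\|_{Z\cap L^\infty_t\Hc}\lesssim\|u_0\|_{\Hc}$.

(ii) Let $\tilde u$ solve \eqref{eq} on $J\ni0$ with error $e$, and let $\|\tilde u\|_{Z(J)}\le L$. If $\|e\|_{Y(J)}+\|u_0-\tilde u(0)\|_{\Hc}=\eps\le\eps_0(L)$, then the solution $u$ exists on $J$, and $u-\tilde u$ is $O_L(\eps)$ in each of these Strichartz norms.
\end{proposition}

\subsection{Minimal blow-up solutions}
Applying Proposition \ref{lwp} to the compact set $\mathcal K$ gives the following.

\begin{lemma}[Local constancy]\label{const}
There is $\delta_0>0$ such that, for $u\in\cA$ and $t_0\in I$, the interval $J=\{|t-t_0|\le\delta_0\la(t_0)^4\}$ lies in $I$, and on $J$
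\[
\la(t)\sim\la(t_0),\qquad|x(t)-x(t_0)|\lesssim\la(t_0).
\]
The restrictions $u|_J$, normalized at $t_0$, are precompact in $L^a_tL^b_x$ for admissible pairs with $\gamma(a,b)=s_c$. If all members of $\cA$ are global, or if $\la\sim1$, then $\delta_0$ may be replaced by any $L$, with constants depending on $L$.
\end{lemma}

We may therefore take $x(t)$ piecewise constant. The lemma implies
\begin{gather}
\la(t)^4\lesssim\operatorname{dist}(t,\partial I),\qquad\la(t)^4\lesssim\la(t_0)^4+|t-t_0|,\label{lam}\\
|x(t)-x(t_0)|\lesssim\la(t_0)+|t-t_0|\qquad\text{if }\la\ge1.\label{speed}
\end{gather}
When it holds for every $L$, applying it at time $t$ gives
\begin{equation}\label{flat}
\la(t)^4\le C_L\la(t_0)^4+|t-t_0|/L.
\end{equation}

As $t$ tends to an endpoint of $I$ we have $e^{-it\Delta^2}u(t)\rightharpoonup0$. Indeed, along a subsequence either $\la\to0$, or $\la\to\infty$, or $\la\sim1$ and $|t|\to\infty$. In each case the claim follows from compactness, together with \eqref{disp} in the last case. Hence we have the \emph{no-waste Duhamel formula}, with weak limits:
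\begin{equation}\label{nw}
u(t)=-i\int_t^{\sup I}e^{i(t-s)\Delta^2}f(u(s))\,ds=i\int_{\inf I}^te^{i(t-s)\Delta^2}f(u(s))\,ds.
\end{equation}

\begin{proof}[Proof of Theorem \ref{enemies}]
Let $s_c<2$. Suppose first that $\operatorname{dist}(t,\partial I)/\la(t)^4$ is not bounded on $\cA$. Then there are $u_n\in\cA$ with $\la_n(0)=1$ whose lifespans contain $[-n^2,n^2]$. Let $t_n$ minimize $\la_n(t)^4+|t|/n$ on this interval. Then $|t_n|\le n$, $\la_n(t_n)\le1$, and
\[
\la_n(t)^4\ge\la_n(t_n)^4-|t-t_n|/n.
\]
Normalize at $t_n$ and pass to a limit. This gives a member of $\cA$ with $\la\ge1$, which is global by \eqref{lam}.

Otherwise $\la(t)^4\sim\operatorname{dist}(t,\partial I)$ on all of $\cA$. After a time reversal and a translation, some member has $\inf I=0$. Rescaling times $t_n\to0$ to $t=1$ and passing to a limit gives a self-similar solution.

Let $s_c\ge2$, so that $5\le d\le8$ and $s_c<4$. Then $f(u)\in L^\infty_tL^b_x$ with $b=\frac{pd}{4(p+1)}\in(1,2)$. If $T=\sup I<\infty$, then \eqref{nw} and Bernstein's inequality give
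\[
\|P_Nu(t)\|_2\lesssim N^{-s_c}\min\{1,(T-t)N^4\}.
\]
So the mass is finite and tends to zero, which is impossible. The same applies to $\inf I$, so all members of $\cA$ are global. By \eqref{flat}, $\la(t)^4-|t|/n$ attains its maximum at some $t_n$. Normalizing at $t_n$ and passing to a limit gives a solution with $\la\le1$.
\end{proof}

\section{Extinction of the scenarios}
In this section we assume Theorem \ref{regular} and derive a contradiction.

\subsection{Self-similar solutions and frequency cascades}
Let $s_c\ne2$, and let $u$ and $s$ be as in Theorem \ref{regular}. Both $2$ and $2\theta$ lie strictly between $s_c$ and $s$, so the energy is finite, and it is positive. Suppose $\la(t_n)\to\infty$ (if $s_c<2$) or $\la(t_n)\to0$ (if $s_c>2$). By compactness and interpolation, $u(t_n)\to0$ in $\dot H^2\cap\dot H^{2\theta}$, which contradicts conservation of energy. Hence $u$ is global and $\la\sim1$.

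Let $\cG$ be the set of global members of $\cA$ with $C^{-1}\le\la\le C$ and $\|u\|_{L^\infty_t\dot H^s}\le C$, where $C$ is so large that $u\in\cG$. On $\cG$ we redefine $\la\equiv1$. If $s_c=2$, we put $\cG=\cA$ and keep $\la$.

In both cases $\cG$ is closed under limits, and Lemma \ref{const} holds for every $L$. The normalized profiles lie in a compact subset of $(\dot H^2\cap L^r)\setminus\{0\}$. Writing $\rho=|u|^2$, we therefore have $\|\nabla^2u\|_2\sim\|u\|_r\sim1$ and
\begin{equation}\label{core}
\int_{B(x(t),C\la(t))}\rho\gtrsim\la(t)^4,\qquad\int_{B(x(t),C\la(t))}|u|^r\gtrsim1,\qquad\int_{B(y,R)}\rho\lesssim R^{2s_c}.
\end{equation}
It remains to show that such a family cannot exist.

We shall use two identities. The first is local conservation of mass:
\begin{equation}\label{mass}
\frac d{dt}\int\phi\rho=2\Im\int\Delta\bar u\,(2\nabla\phi\cdot\nabla u+u\Delta\phi).
\end{equation}
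For the second, let $\mathbf p(v)=-\Im(\bar v\nabla v)$ and $S^0_{jk}(v)=4\Re(\partial_j\partial_kv\,\Delta\bar v)$. For a real vector field $X$ put $A_X=X\cdot\nabla+\frac12\operatorname{div}X$. If $v_t=i(\Delta^2v+H)$, then commuting $\Delta$ with the skew-adjoint operator $A_X$ gives
\begin{equation}\label{mom}
\begin{split}
\frac d{dt}\int X\cdot\mathbf p(v)={}&\int\partial_tX\cdot\mathbf p(v)+\int\nabla X:S^0(v)+2\Re\langle A_Xv,H\rangle\\
&+O\Big(\int|\Delta v|\big(|\nabla^2X||\nabla v|+|\nabla^3X||v|\big)\Big).
\end{split}
\end{equation}
Also $2\Re\langle A_Xu,f(u)\rangle=\frac pr\int|u|^r\operatorname{div}X$. These identities are justified by mollification. Indeed, $\nabla u\in L^1_{t,loc}L^r_x$ by \eqref{str}, applied to spatial difference quotients when $s_c<1$.

The stress tensor is $S(u)=S^0(u)+\frac pr|u|^r\,\mathrm{Id}$. Its integral is uniformly positive definite:
\begin{equation}\label{ell}
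\mathbf S(t):=\int S(u)\,dx=4\int|\xi|^2\,\xi\otimes\xi\,|\hat u|^2d\xi+\frac pr\|u\|_r^r\,\mathrm{Id}\sim\mathrm{Id}.
\end{equation}

\subsection{Solutions of finite mass}
\begin{lemma}\label{finite}
Given $M$ and $\delta>0$, there is $L$ such that $\frac1{2L}\int_{-L}^L\la(t)^4dt\le\delta$ for every $u\in\cG$ with $M(u)\le M$.
\end{lemma}

\begin{proof}
Here $\|u\|_{H^2}\lesssim_M1$ and $\la^4\lesssim M$. For large $K$ put
\[
\Psi(z)=\frac1{\log K}\int_K^{K^2}e^{-|z|^2/R^2}\dR,\qquad X=(z\Psi)*\rho.
\]
Then $|z\Psi|\lesssim K^2$ and $\nabla(z\Psi)=\Psi\,\mathrm{Id}+O(1/\log K)$, and the higher derivatives of $z\Psi$ are $O(1/K)$. By \eqref{mass} and \eqref{mom}, up to an error $O_M(1/\log K)$, the derivative of $\int X\cdot\mathbf p(u)$ is at least
\[
\iint\Psi(x-y)\Big[\rho(y)\Big(4|\Delta u|^2+\frac{dp}r|u|^r\Big)(x)-4\big(|\nabla u||\Delta u|\big)(y)\big(|u||\nabla u|\big)(x)\Big]dx\,dy.
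\]
Write $e^{-|x-y|^2/R^2}=cR^{-d}\int\phi_s^2(x)\phi_s^2(y)\,ds$ with $\phi_s(x)=e^{-|x-s|^2/R^2}$. An integration by parts gives $\|\phi_s\nabla u\|_2^2\le\|\phi_su\|_2\|\phi_s\Delta u\|_2+O_M(1/R)$. Hence
\[
\int\phi_s^2|\nabla u||\Delta u|\int\phi_s^2|u||\nabla u|\le\|\phi_su\|_2^2\|\phi_s\Delta u\|_2^2+O_M(1/R)\,\|\phi_su\|_2\|\phi_s\Delta u\|_2.
\]
So the terms containing derivatives contribute at least $-O_M(1/K)$. By \eqref{core}, the potential term is $\gtrsim\la(t)^4$. Integrating in time, we get
\[
\frac1{2L}\int_{-L}^L\la^4dt\lesssim_M\frac1{\log K}+\frac{K^2}L.
\]
Take $K$ large and then $L$ large.
\end{proof}

Call a time $t$ \emph{$(M,\Lambda)$-light} if $\int_{B(x(t),\Lambda\la(t))}\rho\le M\la(t)^4$.

\begin{lemma}\label{light}
Given $M$ and $\delta>0$, there is $\Lambda$ with the following property. If $u\in\cG$ and $I$ is a compact interval with $|I|\ge\Lambda\max_I\la^4$, then the $(M,\Lambda)$-light times in $I$ have measure at most $\delta|I|$.
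\end{lemma}

\begin{proof}
We claim that there is $L$ such that, for large $\Lambda$ and every light $t_0$, the light times fill at most a fraction $\delta/4$ of the interval $\{|t-t_0|<L\la(t_0)^4\}$.

Fix $L$, and suppose this fails along $\Lambda_n\to\infty$. Normalize at $t_0$ and pass to a limit $u\in\cG$. Then $1\lesssim M(u)\le M$. The times in $(-L,L)$ that are light for infinitely many $n$ have measure at least $\delta L/2$. At such times $M(u)\le M\la(t)^4$, by Fatou's lemma. Thus $\frac1{2L}\int_{-L}^L\la^4\gtrsim\delta/M$, which contradicts Lemma \ref{finite} if $L$ is large. This proves the claim.

Now cover any compact set of light times in $I$ by finitely many of these intervals, with overlap at most two. Its measure is at most $\frac\delta2(|I|+2L\max_I\la^4)$, and it suffices to take $\Lambda\ge2L$.
\end{proof}

\subsection{A virial functional for infinite mass}
\begin{proposition}\label{virial}
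Let $\Sigma\sim\mathrm{Id}$ be a symmetric matrix. There is $c_0>0$, and for each $\delta>0$ there is $M$, such that for all $L,\Lambda\ge1$ the following holds with some $C_*<\infty$.

Let $u\in\cG$, and let $I$ be a compact interval with $\max_I\la=1$. Then there are an absolutely continuous function $\mathcal V$ on $I$ with $|\mathcal V|\le C_*$ and a matrix function $\mathbf X$ on $I$ such that:
\begin{enumerate}
\item[(a)] $|\mathbf X(t)|\lesssim1$ and $\Sigma:\mathbf X(t)\ge c_0$;
\item[(b)] $|\mathbf X(t)-\mathbf X(t_0)|\le\delta$ if $|t-t_0|\le L\la(t_0)^4$;
\item[(c)] $|\mathcal V'(t)-\mathbf X(t):\mathbf S(t)|$ is $O(1)$ for almost every $t$, and is $O(\delta)$ if in addition $t$ is not $(M,\Lambda)$-light.
\end{enumerate}
The implicit constants do not depend on $\delta,M,L,\Lambda$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the construction.} Fix $\nu$ with $\max(2s_c,d-1)<\nu<d$. Fix a smooth, convex, nonincreasing $\chi$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. For a small $\eps>0$ define
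\begin{gather*}
g_R=\eps^{-1}R^{-\nu}\,e^{-x\cdot\Sigma^{-1}x/(2R^2)}*\rho,\qquad\Phi_R=\int_R^\infty g_{R'}\frac{dR'}{R'},\\
X_R=-R^2\chi(\Phi_R)\nabla g_R,\qquad X=\int_{R_0}^{R_1}X_R\dR.
\end{gather*}
Here $R_0=\min_I\la$, and $R_1$ is large depending on $\eps$. Put $Q_R=P_{\le1/R}$ and $v_R=(1-Q_R)u$, and define
\[
\mathcal V(t)=\int_{R_0}^{R_1}\int X_R\cdot\mathbf p(v_R)\,dx\,\dR,\qquad\mathbf X(t)=\nabla X(t,x(t)).
\]

The function $\Phi_R$ is the convolution of $\rho/\eps$ with a kernel comparable to $(R+|x|)^{-\nu}$. So $\Phi_R\lesssim\eps^{-1}R^{2s_c-\nu}$ by \eqref{core}. Put
\[
k_R(x)=\langle x/R\rangle^{-\nu-1},\quad m_R=k_R*\rho,\quad e_R=k_R*|\nabla^2u|^2,\quad\omega_R=\eps^{-1}R^{-\nu}m_R.
\]
The kernel $k_R$ is integrable, since $\nu+1>d$. Each of $\Phi_R$, $m_R$, $e_R$ takes comparable values at points within distance $R$ of each other. Comparing kernels gives $\omega_R+\int_R^\infty\omega_{R'}\,dR'/R'\lesssim\Phi_R$. Since $\Phi_R$ decreases in $R$, for every $C$ and $y$ we have
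\begin{equation}\label{cap}
\int_0^\infty\one_{\Phi_R(y)\le C}\;\omega_R(y)\dR\lesssim C.
\end{equation}
An integration by parts gives
\begin{equation}\label{interp}
k_R*|\nabla z|^2\lesssim(k_R*|z|^2)^{1/2}(k_R*|\nabla^2z|^2)^{1/2}+R^{-2}k_R*|z|^2.
\end{equation}
The $j$-th derivatives of the kernels of $g_R$ and $\Phi_R$ are $O(\eps^{-1}R^{-\nu-j}k_R)$ for $j\ge1$. Using \eqref{mass} and \eqref{interp} for the time derivative, we obtain for $j\ge0$
\begin{equation}\label{Xb}
\begin{split}
|\nabla^jX_R|&\lesssim R^{1-j}\,\omega_R\one_{\Phi_R\le1},\\
|\partial_t\nabla^jX_R|&\lesssim R^{-j}\,\omega_R\one_{\Phi_R\le1}\Big[\Big(\frac{e_R}{m_R}\Big)^{3/4}+\frac1R\Big(\frac{e_R}{m_R}\Big)^{1/2}\Big].
\end{split}
\end{equation}
In particular $|X_R|\lesssim R$. Since $\|v_R\|_2\|\nabla v_R\|_2\lesssim R^3$, we get $|\mathcal V|\lesssim R_1^4$. By \eqref{cap}, $|\nabla X|\lesssim1$ everywhere.

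Only large scales are active near the core. Indeed, $\la^4\ge\la^\nu$ on $I$, because either $\la\equiv1$, or $\la\le1$ and $\nu>4$. So if $|y-x(t)|\le\Lambda'\la(t)$, then \eqref{core} gives $\Phi_R(y)\gtrsim\eps^{-1}(R/\la+\Lambda')^{-\nu}$. For $\eps$ small depending on $\Lambda'$, it follows that
\begin{equation}\label{large}
|y-x(t)|\le\Lambda'\la(t),\quad\Phi_R(y)\lesssim1\qquad\Longrightarrow\qquad R\gtrsim\eps^{-1/\nu}\la(t).
\end{equation}
For such $y$ and $R$ we have $m_R(y)\gtrsim\la^4$ and $e_R\lesssim1$. So \eqref{cap} and \eqref{Xb} give
\begin{equation}\label{slow}
\la|\nabla^2X(t,y)|+\la^4|\partial_t\nabla X(t,y)|\lesssim\eps^{1/\nu}\qquad\text{for }|y-x(t)|\le\Lambda'\la(t).
\end{equation}
Together with Lemma \ref{const}, this proves (b) for small $\eps$.

\textbf{Step 2: positivity.} Write $\partial=R\partial_R$ and $q_R=\nabla\Phi_R\cdot\Sigma\nabla\Phi_R\ge0$. The choice of the Gaussian gives
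\[
-R^2\,\Sigma:\nabla^2g_R=(d-\nu)g_R-\partial g_R.
\]
Also $\partial\Phi_R=-g_R$ and $\partial q_R=-2\nabla\Phi_R\cdot\Sigma\nabla g_R$. With $\chi$ and its derivatives evaluated at $\Phi_R$, we find
\begin{align*}
\Sigma:\nabla X_R&=(d-\nu)\chi g_R-\chi\,\partial g_R+\tfrac12R^2\chi'\,\partial q_R\\
&=(d-\nu)\chi g_R+\partial\big(\tfrac12R^2\chi'q_R-\chi g_R\big)-\chi'g_R^2-R^2\chi'q_R+\tfrac12R^2\chi''g_Rq_R.
\end{align*}
The last three terms are nonnegative. Integrate against $dR/R$ at the point $x(t)$. By \eqref{large} we have $\Phi_{R_0}(x(t))>1$, so the boundary term at $R_0$ vanishes. Hence
\[
\Sigma:\mathbf X(t)\ge(d-\nu)\int_0^1\chi(s)\,ds-O(\eps^{-1}R_1^{2s_c-\nu}).
\]
This proves (a) for large $R_1$.

\textbf{Step 3: a Carleson estimate.} Choose $C_1$ so that $\Phi_R(y)\le1$ implies $\Phi_R\le C_1$ on $B(y,R)$. For fixed $t$ define the measure
\[
d\mu=\omega_R(x)\one_{\Phi_R(x)\le C_1}\,\frac{dx\,dR}{R^{d+1}}.
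\]
For $h\ge0$ we have
\begin{equation}\label{avg}
\int\omega_R\one_{\Phi_R\le1}\,h\,dx\lesssim\int\omega_R\one_{\Phi_R\le C_1}\,(k_R*h)\,\frac{dx}{R^d}.
\end{equation}
Let $D\ge1$. If $|x-y|\le DR$ and $\Phi_R(x)\le C_1$, then $\Phi_{DR}(y)\lesssim\Phi_{DR}(x)\le C_1$. Comparing kernels also gives
\[
R^{-d}\int_{|x-y|\le DR}\omega_R(x)\,dx\lesssim D^\nu\omega_{DR}(y).
\]
By \eqref{cap}, the set $\{(x,R):|x-y|\le DR\}$ therefore has $\mu$-measure $O(D^\nu)$. Summing over dyadic $D$, we get, uniformly in $y$,
\begin{equation}\label{carl}
\int k_R(x-y)\,d\mu\lesssim1,\qquad\int_{|x-y|\ge DR}k_R(x-y)\,d\mu\lesssim\frac1D.
\end{equation}

\textbf{Step 4: the error terms.} We drop the subscript $R$ when no confusion arises. If a kernel $\kappa$ satisfies $\int|\kappa(z)|\langle z/R\rangle^{\nu+1}dz\lesssim1$, then $k*|\kappa*z|^2\lesssim k*|z|^2$. For $R'\le R$ this applies to $Q_{R'}$ and to $(R')^{j-2}\nabla^j\Delta^{-1}(1-Q_{R'})$ with $j=0,1$. Put
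\[
n=k*|\nabla v|^2,\qquad l=k*\big(|\nabla^2Qu|^2+R^{-2}|\nabla v|^2+R^{-4}|v|^2\big).
\]
Then $k*|v|^2\lesssim\min(m,R^4e)$ and $k*|\nabla^2v|^2+l\lesssim e$. By \eqref{interp}, $n\lesssim(me)^{1/2}$.

Apply \eqref{mom} with the field $X_R$, the function $v_R$ and $H=(1-Q_R)f(u)$. The nonlinear term splits as
\[
\langle Av,(1-Q)f(u)\rangle=\langle Au,f(u)\rangle+\langle u,AQf(u)\rangle-\langle AQu,(1-Q)f(u)\rangle,
\]
where $A=A_{X_R}$, and $|AQz|\lesssim\omega\one_{\Phi\le1}R^{-d}\,k*|z|$. Also $|S^0(v)-S^0(u)|\lesssim|\nabla^2Qu|(|\nabla^2u|+|\nabla^2v|)$. Using \eqref{Xb} and \eqref{avg}, we obtain
\begin{equation}\label{V'}
\mathcal V'=\int\nabla X:S(u)\,dx+O\Big(\int\mathcal E\,d\mu\Big),
\end{equation}
where
\[
\mathcal E=e^{3/4}m^{-1/4}n^{1/2}+e^{1/2}l^{1/2}+R^{-d}(k*|u|)(k*|u|^{p+1}).
\]
Let $\mathfrak e=|\nabla^2u|^2+|u|^r$. The bounds above and H\"older's inequality give $\mathcal E\lesssim k*\mathfrak e$. So \eqref{carl} proves the first part of (c).

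Now let $\beta=\min(\frac14,\frac1r)$ and $\eta=\delta^{1/\beta}$; we may assume $\eta\le\frac12$. By compactness there is $\Lambda_0=\Lambda_0(\eta)$ with the following property. If $\ell=\Lambda_0\la(t)$, $B_*=B(x(t),\ell)$ and $u^\flat=Q_\ell u$, then
\[
\mathfrak e^\flat:=|\nabla^2u^\flat|^2+\mathfrak e\,\one_{B_*^c}\qquad\text{satisfies}\qquad\int\mathfrak e^\flat\le\eta.
\]
By \eqref{slow}, for small $\eps$ the main term of \eqref{V'} equals $\mathbf X:\mathbf S+O(\eta)$.

Call $(x,R)$ good if $R\ge\ell/\eta$ and $m_R(x)\ge\ell^4/\eta$, and bad otherwise. At a good point, $Qu=Qu^\flat$ and $v=(1-Q)u^\flat+(1-Q_\ell)u$. With $e^\flat=k*|\nabla^2u^\flat|^2$, the same kernel bounds give
\[
n\lesssim(me^\flat)^{1/2}+\ell^2e,\qquad l\lesssim e^\flat+(\ell/R)^2e.
\]
By H\"older's inequality, the last term of $\mathcal E$ is at most a constant times
\[
(\ell/R)^{d/r'}\,k*|u|^r+\big(k*(|u|^r\one_{B_*^c})\big)^{1/r}(k*|u|^r)^{1/r'}.
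\]
Hence at good points $\mathcal E\lesssim(k*\mathfrak e)^{1-\beta}\big(k*(\mathfrak e^\flat+\eta\mathfrak e)\big)^\beta$. By H\"older's inequality and \eqref{carl}, the good points contribute $O(\eta^\beta)=O(\delta)$.

The bad points contribute at most a constant times
\[
\eta+\sup_{y\in B_*}\int_{\rm bad}k_R(x-y)\,d\mu.
\]
Let $t$ not be $(M,\Lambda)$-light, and let $y\in B_*$. Suppose $|x-y|\le R/\eta$ and $\Phi_R(x)\le C_1$. Then $\Phi_{R/\eta}(y)\lesssim1$. So for small $\eps$, \eqref{large} gives $R\ge\max(\ell/\eta,\Lambda\la)$. Consequently
\[
m_R(x)\gtrsim\eta^{\nu+1}\int_{B(x(t),\Lambda\la)}\rho\ge\eta^{\nu+1}M\la^4.
\]
If $M$ is large depending only on $\eta$, this shows that $(x,R)$ is good. Thus the bad points satisfy $|x-y|>R/\eta$, and by \eqref{carl} they contribute $O(\eta)$. This proves (c).
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Write $\mathbf S_J$ for the average of $\mathbf S$ over an interval $J$. Define
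\[
\Theta(L)=\sup\big\{|\mathbf S_J|:\ u\in\cG,\ J=[t_0,t_0+L'\la(t_0)^4],\ L'\ge L\big\}.
\]
This is nonincreasing in $L$; let $\Theta_\infty$ be its limit. Choose $u_n\in\cG$ and intervals $I_n$ of this form with $L'\to\infty$, such that $\mathbf S_{I_n}\to\Sigma$ and $|\Sigma|=\Theta_\infty$. By \eqref{ell}, $\Sigma\sim\mathrm{Id}$. If $s_c=2$ we rescale, which does not change $\mathbf S$, so that in all cases $\max_{I_n}\la=1$. Then $|I_n|\to\infty$ by \eqref{flat}.

Let $\delta>0$, and choose $L$ with $\Theta(L)^2\le\Theta_\infty^2+\delta^2$. Divide $I_n$ into consecutive intervals $J=[t_J,t_J+L\la(t_J)^4]$ and a remainder of length at most $L$. Expanding the square gives
\[
\sum_J\frac{|J|}{|I_n|}\,|\mathbf S_J-\Sigma|^2\le\Theta(L)^2-|\Sigma|^2+o(1)\le\delta^2+o(1).
\]
Take $M$ from Proposition \ref{virial} and $\Lambda$ from Lemma \ref{light}, and apply the proposition to $u_n$ on $I_n$. For large $n$ we get
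\[
\frac{2C_*}{|I_n|}\ge\frac1{|I_n|}\int_{I_n}\mathcal V'dt\ge\sum_J\frac{|J|}{|I_n|}\,\mathbf X(t_J):\mathbf S_J-O(\delta)\ge c_0-O(\delta).
\]
For small $\delta$ this is false as $n\to\infty$. Hence $E_c=\infty$, and Theorem \ref{main} follows from Proposition \ref{lwp}. \qed

\section{Additional regularity and decay}
In this section we prove Theorem \ref{regular}.

\subsection{The energy-supercritical case}
Here $5\le d\le8$, $p>2$ and $\la\le1$. Given $\eta>0$, choose $N_0$ with $\|P_{\le N_0}u\|_{L^\infty_t\Hc}\le\eta$. Put $b=\frac d{d-4}\in[2,\frac{pd}4]$ and
\[
a_N=N^{4-d/2}\|P_Nu\|_{L^\infty_tL^2_x}\gtrsim\|P_Nu\|_{L^\infty_tL^b_x}.
\]
A priori $a_N\lesssim N^{-k_0}$, where $k_0=d-4-\frac4p>\frac12$. Pairing the two formulas in \eqref{nw} and using \eqref{disp} gives
\[
\|P_Nu(t)\|_2^2\lesssim\int_0^\infty\!\!\int_0^\infty\frac{N^d\,ds\,d\tau}{(1+N^4(s+\tau))^{d/2}}\,\|P_Nf(u)\|^2_{L^\infty_tL^1_x}.
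\]
Since $d\ge5$, this says $a_N\lesssim\|P_Nf(u)\|_{L^\infty_tL^1_x}$.

Let $k$ be the least integer greater than $k_0$. Then $k\le4$, and $k=4$ forces $p\ge4$; so $k<p+1$. The H\"older and Gagliardo--Nirenberg inequalities give
\[
\|f(z)-f(\tilde z)\|_1\lesssim\big(\|z\|_{pd/4}+\|\tilde z\|_{pd/4}\big)^p\|z-\tilde z\|_b,\qquad
\|\nabla^kf(z)\|_1\lesssim\|z\|_{pd/4}^p\|\nabla^kz\|_b.
\]
For $N\le N_0$, apply these to $f(u)-f(P_{\le N_0}u)$, to $f(P_{\le N_0}u)-f(P_{\le N}u)$ and to $f(P_{\le N}u)$. We obtain
\[
a_N\lesssim C(N_0)+\eta^p\sum_{M\le N_0}\min(1,M/N)^k\,a_M.
\]
Fix $N_1\le N_0$, and let $A=\sup_{N\le N_0}a_N\min\{(N/N_1)^{1/4},(N/N_1)^{k_0}\}$, which is finite. Since $k>k_0$, the recurrence gives $A\lesssim C(N_0)N_1^{-1/4}+\eta^pA$. For small $\eta$ we conclude that $a_{N_1}\lesssim N_1^{-1/4}$. Thus $\|P_Nu\|_{L^\infty_tL^2_x}\lesssim N^{-7/4}$ for small $N$, and $u\in L^\infty_t\dot H^s$ for $\frac74<s\le s_c$.

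\subsection{The energy-subcritical case: time differences}
From now on $s_c<2$, so that $\theta<1$. Times range over $\R$ in the global case and over $[1,\infty)$ in the self-similar case; thus $\la\gtrsim1$. For small $h>0$ put
\[
w=u(\cdot+h)-u,\qquad G=f(u(\cdot+h))-f(u),\qquad B=\sup_t\|w(t)\|_2.
\]
We shall prove that
\begin{equation}\label{goal}
B\lesssim h.
\end{equation}

This implies the theorem. Indeed, \eqref{goal} gives $\|\Delta^2u+f(u)\|_2=\|u_t\|_2\lesssim1$ for almost every $t$, and $u(t)\in L^r$ for almost every $t$. At such times, Bernstein's inequality gives
\[
\|P_Nu\|_2\lesssim N^{-4}\big(1+N^{2\theta}\|u\|_r^{r-1}\big).
\]
So we may test $\Delta^2u+f(u)$ against $P_{>1}u$. Since $\langle\Delta^2u,P_{>1}u\rangle\ge0$ and $\|P_{\le1}u\|_r\lesssim1$, we get $\|u\|_r^r\lesssim1+\|u\|_r^{r-1}$. Hence $\|u\|_r\lesssim1$ and $\|P_Nu\|_2\lesssim N^{2\theta-4}$ for $N\ge1$. Finally $4-2\theta>2$.

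To prepare for \eqref{goal}, let $q=p/(1-\theta)$ and $q_0=2/\theta$. The pairs $(q,r)$ and $(q_0,r)$ are admissible, with $\gamma=s_c$ and $\gamma=0$ respectively, and $q\ge q_0>2$. We have $\|e^{it\Delta^2}\|_{L^{r'}\to L^r}\lesssim|t|^{-\theta}$. By the Hardy--Littlewood--Sobolev inequality,
\begin{equation}\label{hls}
\Big\|\int|t-s|^{-\theta}g_1(s)^pg_2(s)\,ds\Big\|_{L^a}\lesssim\|g_1\|_{L^q}^p\|g_2\|_{L^a},\qquad a\in\{q,q_0\}.
\end{equation}

By Lemma \ref{const}, $u(\cdot+h)$ is almost periodic with the same $x(t)$ and $\la(t)$ as $u$. So every estimate below for $u$ also holds for $u(\cdot+h)$. Put $U=|u|+|u(\cdot+h)|$. Then $w_t=i(\Delta^2w+G)$ and $|G|\lesssim U^p|w|$, so on any spacetime region
\begin{equation}\label{G}
\|G\|_{L^{q_0'}_tL^{r'}_x}\lesssim\|U\|^p_{L^q_tL^r_x}\|w\|_{L^{q_0}_tL^r_x}.
\end{equation}
Duhamel's formula on $[t,t+h]$ shows that $B<\infty$, and \eqref{nw} holds for $w$ with source $G$. On an interval of local constancy, \eqref{str} and \eqref{G} give $\|w\|_{L^a_tL^b_x}\lesssim B$ for all admissible pairs with $\gamma(a,b)=0$.

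\begin{lemma}\label{low}
Let $K,\eps>0$, and let $J$ be a unit interval on which $\la\gtrsim1$. Then
\[
\|P_{\le K}w\|_{L^\infty_t(J;L^2_x)}\le C_{K,\eps}\,h+\eps\|w\|_{L^{q_0}_t(J;L^r_x)}.
\]
\end{lemma}

\begin{proof}
Let $y=P_{\le K}w$, and let $J'\subset J$ have length $\tau$. The equation for $u$ shows that $\|P_{\le K}u_t\|_2$ has integral $O_K(1)$ on unit intervals. Hence $\int_{J'}\|y\|_2\lesssim_Kh$. Using the equation for $w$,
\[
\sup_{J'}\|y\|_2\le\frac1\tau\int_{J'}\|y\|_2+\int_{J'}\|y_t\|_2\lesssim_K\frac h\tau+\tau\sup_{J'}\|y\|_2+\tau^{1/q_0}\|w\|_{L^{q_0}_t(J;L^r_x)}.
\]
Take $\tau$ small.
\end{proof}

\textbf{Proof of \eqref{goal} in the self-similar case.} For $k\ge0$ let $J_k=[2^k,2^{k+1}]$ and $c_k=\|w\|_{L^{q_0}_t(J_k;L^r_x)}$. The sequence $c_k$ is bounded. Let $N=K2^{-k/4}$. By \eqref{disp},
\[
\|P_{>N}e^{i\tau\Delta^2}\|_{L^{r'}\to L^r}\lesssim|\tau|^{-\theta}(1+N^4|\tau|)^{-\theta}.
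\]
For $t\in J_k$, insert this in the forward formula \eqref{nw} for $P_{>N}w(t)$ and use \eqref{hls}. The part $s-t\le\delta2^k$ is small for small $\delta$, because $U$ is then small in $L^q_tL^r_x$ on intervals of that length. The rest carries a factor $(K^4\delta)^{-\theta}$. So for any $\eps>0$ and large $K$,
\[
\|P_{>N}w\|_{L^{q_0}_t(J_k;L^r_x)}\le\eps\sum_{j\ge k}2^{-(j-k)/q_0}c_j.
\]
Lemma \ref{low}, rescaled to $J_k$, and Bernstein's inequality bound the same norm of $P_{\le N}w$ by $Ch\,2^{-k(1-s_c/4)}+\eps c_k$. Hence
\[
c_k\le Ch\,2^{-k/2}+2\eps\sum_{j\ge k}2^{-(j-k)/q_0}c_j.
\]
For small $\eps$, iteration gives $c_k\lesssim h2^{-k/2}$. Then \eqref{nw}, \eqref{str} and \eqref{G} give $B\lesssim\sum_kc_k\lesssim h$. \qed

\medskip
\textbf{Proof of \eqref{goal} in the global case.} By Lemma \ref{low}, it suffices to find $K$, independent of $h$ and $t_0$, such that $\|P_{>K}w(t_0)\|_2\le B/2$. Translate so that $t_0=0$ and $x(0)=0$, and put $\la_0=\la(0)$.

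Suppose that $G=G_1+G_2$ with $\|G_1\|_{L^{q_0'}_tL^{r'}_x}\le\eps B$. The part $G_1$ contributes $O(\eps B)$ in $L^2$ to each formula in \eqref{nw}. Pairing the remaining parts gives
\begin{equation}\label{dd}
\|P_{>K}w(0)\|_2^2\lesssim\eps B^2+\int_0^\infty\!\!\int_{-\infty}^0\big|\big\langle P_{>K}^2e^{i(\tau-t)\Delta^2}G_2(t),G_2(\tau)\big\rangle\big|\,d\tau\,dt.
\end{equation}
We shall choose $G_1$ so that the integral is $O_\eps(K^{-1}B^2)$, which is enough.

Let $d\ge5$. Take $G_1=G\one_{|t|\le\delta}$ with $\delta$ small. Let $b=\max(1,\frac{2d}{d+8})$ and $\frac1{\tilde b}=\frac1b-\frac4d$. Then $2\le\tilde b<\frac{2d}{d-4}$, so $w$ is $O(B)$ in $L^1_tL^{\tilde b}_x$ on unit intervals. Since $U^p\in L^\infty_tL^{d/4}_x$, the source $G$ is $O(B)$ in $L^1_tL^b_x$ on unit intervals. By \eqref{disp}, the operator in \eqref{dd} has $L^b\to L^{b'}$ norm $O(K^{-2\beta}|t-\tau|^{-\beta})$, where $\beta=\min(\frac d2,4)>2$. This gives the required bound.

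Let $d\le4$. We use the following estimate, proved in the next subsection.

\begin{proposition}\label{ext}
Let $d\le4$ and $\eps>0$. There is $V$, independent of $h$ and $t_0$, such that $\|G\,\one_{|x|\ge24V(\la_0+|t|)}\|_{L^{q_0'}_tL^{r'}_x}\le\eps B$.
\end{proposition}

Let $G_1$ be the restriction of $G$ to the union of this region and $\{|t|\le\delta\la_0^4\}$, with $\delta$ small. Since $\la_0\ge1$, the part $G_2$ is supported where $|t|\ge\delta$ and $|x|\le C_{V,\delta}|t|$. When $K^3\gg C_{V,\delta}$, the phase of the kernel in \eqref{dd} is nonstationary on the supports. The kernel is then $O_n(K^d(K^4|t-\tau|)^{-n})$ for all large $n$. Moreover $\|G_2(t)\|_1\lesssim_{V,\delta}|t|^d\|G(t)\|_{r'}$. This again gives the required bound. \qed

\subsection{The solution outside a cone}
We prove Proposition \ref{ext}. By time reversal it suffices to consider $t\ge0$. For $R,V\ge1$ put
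\[
\Omega_\kappa(t)=\{|x|\ge\kappa(R+Vt)\},\qquad z^s=\Big(1-\varphi\Big(\frac{2x}{R+Vs}\Big)\Big)z(s).
\]
The idea of the next lemma is that a straight line through a point outside a convex cone cannot meet the cone both in the past and in the future.

\begin{lemma}\label{enss}
Let $(z,H,\mathcal B)$ be $(u,f(u),1)$ or $(w,G,B)$. Let $0<\delta\le1$, $1\le\kappa\le3-\delta$ and $0\le t\le T\le\infty$. Then
\[
\begin{split}
\|z(t)\|_{L^r(\Omega_{\kappa+\delta}(t))}\lesssim\delta^{-C}\Big(&\|e^{it\Delta^2}z^0\|_r+\|e^{i(t-T)\Delta^2}z^T\|_r\\
&+\int_0^T\frac{\|H(s)\|_{L^{r'}(\Omega_\kappa(s))}}{|t-s|^\theta}\,ds+\frac{\mathcal B}{(R+Vt)^2}\Big),
\end{split}
\]
uniformly in $R$ and $V$. The second term is omitted if $T=\infty$.
\end{lemma}

\begin{proof}
Let $\mathbf v(\xi)=-4|\xi|^2\xi$ be the group velocity. Cover the unit sphere by $O(\delta^{1-d})$ caps of radius $c\delta$, where $c$ is a small constant. Fix one cap, with center $e$. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,-1]$ and $\zeta=1$ on $[1,\infty)$, and put
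\[
m^+(\xi)=\zeta\Big(\frac{\mathbf v\cdot e-(\kappa+\delta/2)V}{c\delta\sqrt{V^2+|\mathbf v|^2}}\Big),\qquad m^-=1-m^+.
\]
Then $|\nabla^jm^\pm|\lesssim\delta^{-j}(V^{1/3}+|\xi|)^{-j}$. For $x/|x|$ in the cap, expand $m^-(D)z(t)$ by Duhamel's formula from time $0$, and $m^+(D)z(t)$ from time $T$, using \eqref{nw} if $T=\infty$. By Mikhlin's theorem and \eqref{disp}, the data $z^0,z^T$ and the source $H\one_{\Omega_\kappa}$ give the first three terms.

The remaining parts of the data and the source are supported where $|y|\le\kappa(R+Vs)$. They are propagated by the kernel of $m^\pm(D)e^{i(t-s)\Delta^2}$ with $\pm(s-t)\ge0$. Its phase has gradient $\Xi=x-y+(s-t)\mathbf v$. Let $x\in\Omega_{\kappa+\delta}(t)$ and $W=|x|+V|s-t|$. We claim that on the support of $m^\pm$,
\[
|\Xi|\gtrsim\delta\,(W+|s-t||\mathbf v|).
\]
If $|s-t||\mathbf v|\ge10W$, this is clear, since $|y|\le3W$. Otherwise
\[
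\Xi\cdot e\ge|x|-\kappa(R+Vt)+\tfrac\delta2V(s-t)-O(c\delta W)\gtrsim\delta W.
\]
Here we used $|x|-\kappa(R+Vt)\ge\frac{\delta|x|}{\kappa+\delta}$ and $V(t-s)\le\frac{|x|}{\kappa+\delta}$. This proves the claim.

Each integration by parts therefore gains a factor $\delta^{-2}W^{-1}(V^{1/3}+|\xi|)^{-1}$. So the kernel is $O_n(\delta^{-2n}W^{-n})$ for all $n>d$. The $L^1_y$ norms of the remaining parts are $O(W^d\mathcal B)$, after integration over unit time intervals in the case of the source. Taking $n$ large gives the last term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Below, $o_V(1)$ denotes a quantity that tends to zero as $V\to\infty$, uniformly in $h$, $t_0$ and $T$. We use the following consequence of compactness: if $z=u$ and $R\ge V\la_0$, then $\|u^s\|_{\Hc}=o_V(1)$ for all $s\ge0$. This holds by \eqref{lam} and \eqref{speed}, since the cutoffs are uniformly bounded on $\Hc$ and converge strongly to the identity.

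\textbf{Step 1: bounds on a single time window.} Let
\[
\mathcal D(t_0,T)=\{t_0\le t\le t_0+T,\ |x-x(t_0)|\ge4V(\la(t_0)+T)\}.
\]
We claim that there is $C_2$ such that, for small $\eta$ and large $V$, and for all $t_0$ and $T$,
\begin{equation}\label{window}
\|u\|_{L^q_tL^r_x(\mathcal D(t_0,T))}\le\eta,\qquad\|w\|_{L^{q_0}_tL^r_x(\mathcal D(t_0,T))}\le C_2B.
\end{equation}
By \eqref{lam} there is $C_3$ such that $T\ge C_3\la(t_0)$ implies $\la\le T/64$ on $[t_0,t_0+T]$. If $T\le C_3\la(t_0)$, the time interval is covered by boundedly many intervals of local constancy. Then \eqref{window} follows from Lemma \ref{const}.

We proceed by induction from $T/64$ to $T$, for all base times at once. We may assume $T\ge C_3\la(t_0)$. Translate to $t_0=0$ and $x(0)=0$, and take $R=V(\la_0+T)$. By \eqref{speed}, for $0\le t\le T$ the region $\Omega_1$ is covered by the $64$ sets $\mathcal D(jT/64,T/64)$, $0\le j<64$. Also $\mathcal D(0,T)\subset\Omega_2$. So Lemma \ref{enss} with $\kappa=\delta=1$, together with \eqref{str} and \eqref{hls}, bounds the two norms in \eqref{window} by
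\[
o_V(1)+C\eta^{p+1}\qquad\text{and}\qquad CB+C\eta^pC_2B.
\]
This closes the induction if $C_2$ is large, then $\eta$ is small, and then $V$ is large.

\textbf{Step 2: summation over windows.} Now take $\Omega_\kappa=\{|x|\ge8\kappa V(\la_0+t)\}$; that is, replace $(R,V)$ by $(8V\la_0,8V)$. Put $I_0=[0,\la_0]$ and $I_k=[2^{k-1}\la_0,2^k\la_0]$ for $k\ge1$. Let $a_k(\kappa)$ be the $L^q_tL^r_x$ norm of $u$ on the part of $\Omega_\kappa$ with $t\in I_k$. By Step 1, $a_k(1)\le\eta$.

Lemma \ref{enss} with $T=\infty$, \eqref{hls} and H\"older's inequality give
\begin{equation}\label{rec}
a_k(\kappa+\delta)\lesssim\delta^{-C}\Big(\ell_k+\sum_j2^{-|k-j|/q}a_j(\kappa)^{p+1}\Big),
\end{equation}
where we used $\theta-\frac1q\ge\frac1q$, and where
\[
\ell_k=\|e^{it\Delta^2}u^0\|_{L^q_t(I_k;L^r_x)}+\|(8V(\la_0+t))^{-2}\|_{L^q(I_k)}.
\]

We claim that $\sum_k\ell_k^2=o_V(1)$. Summing \eqref{disp} over $N$ shows that $|\nabla|^{-2s_c}e^{it\Delta^2}$ maps $L^{r'}$ to $L^r$ with norm $O(|t|^{-2/q})$. So if $g_k$ is supported in $I_k$ and has norm one in $L^{q'}_tL^{r'}_x$, then
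\[
\Big|\Big\langle\int e^{-it\Delta^2}g_k\,dt,\int e^{-it\Delta^2}g_j\,dt\Big\rangle_{\dot H^{-s_c}}\Big|\lesssim2^{-|k-j|/q}.
\]
Schur's test and duality give $\sum_k\|e^{it\Delta^2}u^0\|^2_{L^q_t(I_k;L^r_x)}\lesssim\|u^0\|_{\Hc}^2$, and the claim follows.

Let $\beta=\frac1{2q(p+1)}$, and define the envelopes
\[
A_k(\kappa)=\sup_j2^{-\beta|k-j|}a_j(\kappa),\qquad L_k=\sup_j2^{-\beta|k-j|}\ell_j.
\]
Then $\sum L_k^2=o_V(1)$, and \eqref{rec} becomes
\begin{equation}\label{dg}
A_k(\kappa+\delta)\lesssim\delta^{-C}\big(L_k+A_k(\kappa)^{p+1}\big).
\end{equation}
We claim that $A_k(2)^{p+1}\le L_k$. If not, the numbers $y_n=A_k(2-2^{-n})\ge A_k(2)>0$ satisfy $y_{n+1}\le C^{n+1}y_n^{p+1}$ and $y_0\le\eta$. For small $\eta$ this forces $y_n\to0$, which is a contradiction. One more application of \eqref{dg} gives $A_k(3)\lesssim L_k$. Hence $\sum_ka_k(3)^2=o_V(1)$, and the same holds for $u(\cdot+h)$.

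Since $d\le4$, we have $p\ge2$. By \eqref{G} and \eqref{window},
\[
\|G\one_{\Omega_3}\|_{L^{q_0'}_tL^{r'}_x}\lesssim\sum_k\|U\one_{\Omega_3}\|^p_{L^q_t(I_k;L^r_x)}\,C_2B=o_V(1)\,B.
\]
This proves the proposition, and with it Theorem \ref{regular}.
\end{proof}

\section{Appendix: proof of Theorem \ref{compact}}
Closedness of $\cA$ follows from Proposition \ref{lwp}(ii). The small data theory keeps its members away from zero. The rest relies on the following lemma.

\begin{lemma}\label{PS}
Let $u_n$ be solutions on compact intervals $I_n\ni0$ with $\limsup\|u_n\|_{L^\infty_t\Hc}\le E_c$. Assume that the $Z$ norms on both $I_n\cap\{t\ge0\}$ and $I_n\cap\{t\le0\}$ tend to infinity. Then there are $t_n\ge0$ with $\|u_n\|_{Z([0,t_n])}\le1$ such that, along a subsequence and modulo scaling and translation, $u_n(t_n)$ converges in $\Hc$ to the datum of a member of $\cA$.
\end{lemma}

\begin{proof}
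\textbf{Step 1: one bubble.} We use the refined Gagliardo--Nirenberg inequality \cite{BM,GMO}
\[
\||\nabla|^\sigma g\|_{b_1}\lesssim\||\nabla|^{\sigma_1}g\|^{1-\vartheta}_{(1-\vartheta)b_1}\Big(\sup_NN^{-4/p}\|P_Ng\|_\infty\Big)^\vartheta,\qquad\sigma=(1-\vartheta)\sigma_1-\frac{4\vartheta}p.
\]
For small $\vartheta>0$ the pair $((1-\vartheta)a_1,(1-\vartheta)b_1)$ is admissible. Apply the inequality on the interval $[0,T_n]$ on which $\|u_n\|_Z=1$, and bound the first factor by \eqref{str}. We find $t_n\in[0,T_n]$, $x_n$ and $N_n$ with $N_n^{-4/p}|P_{N_n}u_n(t_n,x_n)|\gtrsim1$.

After applying the symmetries we may assume $t_n=0$ and $u_n(0)\rightharpoonup\phi\ne0$. Put $\psi_n=u_n(0)-\phi$, and suppose that $\|\psi_n\|_{\Hc}\ge c>0$. Let $v$ and $z_n$ be the solutions with data $\phi$ and $\psi_n$. Fix a large $L$. Let $J_n\subset I_n$ be the largest interval with left endpoint $0$ on which $\|v\|_Z+\|z_n\|_Z\le L$. Along a subsequence, the right endpoints converge in $[0,\infty]$.

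\textbf{Step 2: decoupling.} By \eqref{str}, $z_n$ is bounded on $J_n$ in Strichartz spaces with a positive number of derivatives. By the equation and the Aubin--Lions lemma, $\one_{J_n}z_n$ converges almost everywhere along a subsequence, and $\one_{J_n}f(z_n)$ converges weakly in $Y$. The limit of $z_n$ is a solution with zero data, so both limits vanish.

The set $\{e^{-it\Delta^2}v(t):t\in\bigcup J_n\}$ is precompact in $\Hc$. For fixed $g\in\Hc$, the functions $\one_{[0,t]}(s)\,|\nabla|^{2s_c}e^{is\Delta^2}g$, $t\ge0$, form a precompact subset of $Y^*$, because $a_2<\infty$. So Duhamel's formula for $z_n$ gives
\begin{equation}\label{orth}
\sup_{t\in J_n}\big|\langle v(t),z_n(t)\rangle_{\Hc}\big|\to0.
\end{equation}

Next let $e_n=\one_{J_n}\big(f(v+z_n)-f(v)-f(z_n)\big)$. For every $\eps>0$ we have $|e_n|\le\eps|z_n|^{p+1}+C_\eps|v|^{p+1}$, and $e_n\to0$ almost everywhere. As in \cite{BL}, dominated convergence shows that $e_n\to0$ in $L^{a_2'}_tL^{b_0/(p+1)}_x$. This space is $Y$ if $\sigma=0$. If $\sigma>0$, then for small $\eps$ the chain rule and \eqref{str} also bound $e_n$ in $L^{a_2'}_t\dot W_x^{\sigma+\eps,b}$, where $\frac db=\frac d{b_2'}+\eps$. By interpolation, $e_n\to0$ in $Y$ in all cases.

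\textbf{Step 3: the contradiction.} By Proposition \ref{lwp}(ii), $u_n-v-z_n\to0$ in $Z\cap L^\infty_t\Hc$ on $J_n$. With \eqref{orth} this gives
\[
\|v(t)\|^2_{\Hc}+\|z_n(t)\|^2_{\Hc}\le E_c^2+o(1)\qquad\text{on }J_n.
\]
By the small data theory, both norms are bounded below, independently of $t$, $n$ and $L$. So for large $n$ both are at most some $E'<E_c$ that does not depend on $L$.

Choose $L>2\mathcal Z(E')$. Then the constraint defining $J_n$ is not attained, so $J_n=I_n\cap[0,\infty)$. Hence $\|u_n\|_{Z(J_n)}\le L+1$, contrary to the hypothesis. Therefore $\psi_n\to0$ along a subsequence. By stability, the solution with datum $\phi$ belongs to $\cA$.
\end{proof}

Since $\mathcal Z(E)=\infty$ for $E>E_c$, sequences as in Lemma \ref{PS} exist, and so $\cA$ is nonempty.

Now let $u_n\in\cA$ be arbitrary, and apply the lemma on large compact subintervals. After the symmetries, $u_n(0)\to u(0)$ with $u\in\cA$. The original time origin has become $-\tau_n\le0$, where $\|u_n\|_{Z([-\tau_n,0])}\le1$. Choose $T$ with $-T$ in the lifespan of $u$ and $\|u\|_{Z([-T,0])}>2$. By stability, $\tau_n\le T$ for large $n$. Along a subsequence $\tau_n\to\tau$, and $u_n(-\tau_n)\to u(-\tau)$ in $\Hc$. This proves Theorem \ref{compact}. \qed

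\end{document}
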